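# Dimension-free injectivity and distortion theorems for quasiconformal maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** A locally injective quasiconformal map of the unit ball in dimension $n\ge3$ is injective on a ball whose radius depends only on the linear dilatation, and not on $n$. The quasisymmetry function of a quasiconformal map is also independent of $n$. Both results hold for arbitrary norms. We then answer a question of Vuorinen: for fixed $K$, the linear dilatation of $K$-quasiconformal maps tends to $1$ as $n\to\infty$.

## 1. Introduction

Let $X,Y$ be real normed spaces of the same finite dimension $n\ge2$. In each, normalize Lebesgue measure so that the unit ball has measure $1$. The letters $C,c$ denote positive absolute constants, independent of $n$ and of the norms.

Let $\Omega\subset X$ be a domain and $Q\ge1$. A *$Q$-immersion* is a local homeomorphism $f\in W^{1,n}_{\rm loc}(\Omega,Y)$ whose derivative is invertible a.e. and satisfies
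$$\|Df\|^n\le Q^{n-1}J,\qquad \|(Df)^{-1}\|^nJ\le Q^{n-1}\qquad\text{a.e.},$$
where $J$ is the absolute Jacobian. A *$Q$-embedding* is an injective $Q$-immersion. In Euclidean space these are the $K$-quasiconformal maps with $K=Q^{n-1}$.

Write $L(x,r)$ and $\ell(x,r)$ for the maximum and minimum of $|f(z)-f(x)|$ on $|z-x|=r$. The *linear dilatation* is
$$H(x,f)=\limsup_{r\to0}L(x,r)/\ell(x,r).$$
A local homeomorphism with $H(x,f)\le H$ everywhere is a $4H$-immersion, and an $H$-immersion if the norms are Euclidean (Section 2).

### Previous results

**Injectivity.** Zorich [Z1] proved that a quasiconformal immersion $\mathbb R^n\to\mathbb R^n$, $n\ge3$, is a homeomorphism. Martio, Rickman and Väisälä [MRV] proved that a quasiconformal immersion of the unit ball is injective on a ball of radius $\psi(n,K)>0$.

For the smaller class of locally bi-Lipschitz maps, John [J] obtained a radius independent of the dimension. Zorich [Z2, Z3] took up the dependence on $n$ in the quasiconformal case. To my knowledge, no lower bound in terms of $H$ alone was known. The preprint [Z4] outlines a proof of a global inversion theorem in Hilbert space. It gives no radius and is not used here.

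**Distortion.** Gehring [G] proved $H(x,f)\le e^{a_nQ}$, where $a_n$, the modulus of a Teichmüller ring, tends to infinity with $n$. Vuorinen [Vu1] proved that $K$-quasiconformal maps of $\mathbb R^n$ satisfy
$$L(x,r)/\ell(x,r)\le s(K):=\exp\big(6(K+1)^2\sqrt{K-1}\big).\tag{1}$$
Seittenranta [S] proved $H(x,f)\le s(K)$ in arbitrary domains.

Since $K$ can equal $H^{n-1}$, these bounds degenerate when $H$ is fixed and $n\to\infty$. A bound depending only on $H$ is the uniform finite-dimensional form of Väisälä's problem of whether metric quasiconformality implies quasisymmetry in Banach spaces [V2].

Vuorinen [Vu2, Part 1] asked whether $s(K)$ in Seittenranta's theorem can be replaced by $s(n,K)$ with $\lim_{n\to\infty}s(n,K)=1$ for each fixed $K$.

### New results

**Theorem A.** If $n\ge3$, every $Q$-immersion $f:B(0,1)\to Y$ is injective on $B(0,e^{-CQ^3})$.

**Theorem B.** Let $n\ge2$, $0<R\le\infty$, and let $f:B(x_0,R)\to Y$ be a $Q$-embedding. For distinct $x,a,b\in B(x_0,R/5)$,
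$$\frac{|f(a)-f(x)|}{|f(b)-f(x)|}\le\eta_Q\Big(\frac{|a-x|}{|b-x|}\Big),\qquad \eta_Q(t)=(2Q)^{CQ}\max\{t^Q,t^{1/Q}\}.$$

**Theorem C.** Let the norms be Euclidean, $n\ge2$ and $Q\le2$. Every $Q$-embedding of $\mathbb R^n$ satisfies
$$L(x,r)/\ell(x,r)\le\exp\big(C(Q-1)^{1/8}\big).$$
The same bound holds for $H(x,f)$ when $f$ is a $Q$-embedding of any domain.

Taking $Q=K^{1/(n-1)}$ answers Vuorinen's question affirmatively, with $s(n,K)=1+O_K(n^{-1/8})$.

Section 6 shows that exponential dependence on $Q$ is necessary in Theorems A and B. It also gives a Hilbert space corollary under an approximation hypothesis. The unrestricted infinite-dimensional problems are not settled here.

### Method

Theorem A rests on the continuation principle of Gutú and Jaramillo [GJ, Theorems 2.6 and 4.1], which goes back to Hadamard, John, Rheinboldt and Plastock. A mean value inequality prevents a partial lift from escaping, so the lift can be completed.

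We apply this principle to triangles instead of paths, with Morrey's inequality as the mean value inequality. An $L^n$ bound on the inverse derivative then replaces their pointwise bound, because $n>2$. The triangles are chosen at random, in the spirit of Federer–Fleming averaging.

Theorem B follows Reshetnyak's approach through $\log|f|$ [R]. It uses Trudinger's inequality [T] and Moser's iteration [M], in forms whose constants do not depend on $n$. Theorem C adds concentration of measure.

## 2. Preliminaries

We use the following standard facts [V1, §§32–34], which do not depend on the norms.

- A homeomorphism with bounded $H(x,f)$ is quasiconformal.
- A quasiconformal map belongs to $W^{1,n}_{\rm loc}$ and is differentiable a.e., with invertible derivative.
- It preserves null sets and obeys the change of variables formula. Its inverse is quasiconformal.

In particular, the inverse of a $Q$-embedding is a $Q$-embedding.

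To compare $Q$ with $H$, let $A$ be linear, with $a=\|A\|$, $b=\|A^{-1}\|^{-1}$ and $a\le Hb$. The image of the closed unit ball is convex. It contains $B(0,b)$ and a segment $[-w,w]$ with $|w|=a$. It therefore contains at least $a/b$ disjoint balls of radius $b/2$, centered on $[-w/2,w/2]$. Hence $J\ge2^{-n}ab^{n-1}$, and $a^n\le(4H)^{n-1}J$. The same argument applies to $A^{-1}$. For Euclidean norms, singular values give $H$ in place of $4H$.

Put $\theta=1-1/n$, and let $|du|$ denote the dual norm of the differential. For a $Q$-embedding $f$, a locally Lipschitz function $u$ and a Borel weight $w\ge0$, change of variables gives
$$\|(w\circ f)\,d(u\circ f)\|_n\le Q^\theta\|w\,du\|_n.\tag{2}$$
In polar coordinates $dx=nr^{n-1}dr\,d\sigma$, where $\sigma$ is a probability measure on the unit sphere. So if $u$ is $\log|f-y|$ truncated to an interval of length $T$, then
$$\|du\|_n\le Q^\theta(nT)^{1/n}.\tag{3}$$
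For a continuous $W^{1,n}$ function $u$ on $a\le|x|\le b$, Hölder's inequality gives
$$\int|u(b\omega)-u(a\omega)|\,d\sigma(\omega)\le n^{-1/n}\big(\log(b/a)\big)^\theta\|du\|_n.\tag{4}$$
Finally, embeddings are open maps, so
$$B(f(x),\ell(x,r))\subset f(B(x,r))\subset B(f(x),L(x,r)).\tag{5}$$

## 3. Proof of Theorem B

**Lemma 1.** Let $D$ be a ball and $u\in W^{1,n}(D)$. Suppose $u=0$ on a set of measure at least $|D|/2$, and $u\ge t$ on a set of measure $e^{-ns}|D|$. Then
$$t\le18(1+s)^\theta\|du\|_n.$$

*Proof.* By scaling, $D$ is the unit ball. We show that if $E\subset D$ and $|E|=e^{-ns}$, then the averages of any $u\in W^{1,n}(D)$ satisfy
$$|u_E-u_D|\le6(1+s)^\theta\|du\|_n.\tag{6}$$
Applying this to both sets proves the lemma, since the zero set has $s\le1$.

We may assume that $u$ is smooth. Let $h=|du|1_D$, let $h^*$ be its decreasing rearrangement, and put $h^{**}(v)=v^{-1}\int_0^vh^*$. Then $h^{**}(v)\le v^{-1/n}\|h\|_n$. Hardy's inequality gives $\|h^{**}\|_n\le2\|h\|_n$.

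Let $\xi,\zeta$ be independent and uniform in $E,D$, and put $a=e^{-s}/2$. For $0\le\tau\le1$, the density of $(1-\tau)\xi+\tau\zeta$ is at most
$$\max\{(1-\tau)e^{-s},\tau\}^{-n}\le\max\{a,\tau\}^{-n}.$$
Integrate $du$ along $[\xi,\zeta]$ and take expectations:
$$|u_E-u_D|\le2a\,h^{**}(a^n)+2\int_a^1h^{**}(\tau^n)\,d\tau.$$
The first term is at most $2\|h\|_n$. By Hölder's inequality, the integral is at most
$$\Big(\int_0^\infty h^{**}(\tau^n)^n\tau^{n-1}d\tau\Big)^{1/n}\big(\log(1/a)\big)^\theta\le2\|h\|_n(1+s)^\theta.$$
This proves (6). ∎

**Lemma 2.** If $u\in W^{1,n}$ has compact support in the unit ball, then $\|u\|_{2n}\le90\|du\|_n$.

*Proof.* Normalize $\|du\|_n=1/18$. Lemma 1, applied to $|u|$ on $B(0,2)$, gives $|\{|u|\ge t\}|\le(2e)^ne^{-nt}$. Hence
$$\int|u|^{2n}\le(2e)^n\frac{(2n)!}{n^{2n}}\le(8e)^n<5^{2n}.\qquad∎$$

**Proposition 3.** If $f:B(z,r)\to Y\setminus\{0\}$ is a $Q$-embedding, the oscillation of $\log|f|$ on $B(z,r/2)$ is at most $CQ\log(2Q)$.

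*Proof.* Rescale so that the domain is the unit ball $D$ and $v=\log|f|$ has median $0$.

*Step 1: exponential integrability.* Let $t>0$ and suppose $|\{v\ge t\}|=e^{-ns}$. Lemma 1 and (3), applied to $\min(v^+,t)$, give
$$t\le36(1+s)^\theta Q^\theta t^{1/n}.$$
Thus $t\le\kappa(1+s)$ with $\kappa=36^2Q$, so $|\{v\ge t\}|\le e^{n-nt/\kappa}$. The same holds for $-v$. With $\alpha_0=1/(2\kappa)$, integration gives
$$\int_De^{\pm n\alpha_0v}\le1+e^n\le3^n.\tag{7}$$

*Step 2: an energy inequality.* Let $\phi\ge0$ be Lipschitz with compact support in $D$. Put $\psi=\phi\circ f^{-1}$, and let $\alpha\ne0$. For any norm, Euler's identity gives
$$\operatorname{div}(|y|^{n\alpha-n}y)=n\alpha|y|^{n\alpha-n}\quad\text{on }Y\setminus\{0\}.$$
Integrate against $\psi^n$. The factors $n$ cancel, leaving
$$|\alpha|\int\psi^n|y|^{n\alpha-n}\le\int\psi^{n-1}|y|^{n\alpha-n+1}|d\psi|.$$
By Hölder's inequality, $\|\psi\,d(|y|^\alpha)\|_n\le\||y|^\alpha d\psi\|_n$. Applying (2) to $f$ and to $f^{-1}$ gives
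$$\|\phi\,d(e^{\alpha v})\|_n\le Q^2\|e^{\alpha v}d\phi\|_n.$$
Lemma 2 now yields
$$\|\phi e^{\alpha v}\|_{2n}\le180Q^2\|e^{\alpha v}d\phi\|_n.\tag{8}$$

*Step 3: iteration.* Let $D_j=B(0,\frac12+2^{-j-1})$ and $N_j=\|e^{\pm\alpha_0v}\|_{L^{2^jn}(D_j)}$. Use (8) with $\alpha=\pm2^j\alpha_0$. Choose $\phi$ supported in $D_j$, equal to $1$ on $D_{j+1}$, with $|d\phi|\le2^{j+3}$. Then
$$N_{j+1}\le(1440\,Q^22^j)^{2^{-j}}N_j.$$
By (7), $N_0\le3$. Hence $e^{\pm\alpha_0v}\le CQ^4$ on $B(0,1/2)$, and $|v|\le CQ\log(2Q)$ there. ∎

*Proof of Theorem B.* Suppose $f$ is a $Q$-embedding on $B(x,2r)$. Proposition 3 applies to $f-f(x)$ on $B(z,r)$ whenever $|z-x|=r$.

A circle of radius $r$ in a normed plane has length at most $8r$. So any two points of the sphere are joined by nine steps on the sphere, each shorter than $r/2$. Therefore
$$L(x,r)\le\Lambda\,\ell(x,r),\qquad\Lambda=(2Q)^{CQ}.\tag{9}$$

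Next, if $r<r'$ and $\overline B(x,r')$ lies in the domain, then
$$\log\frac{\ell(x,r')}{L(x,r)}\le Q\log\frac{r'}r,\qquad \log\frac{r'}r\le Q\log\frac{L(x,r')}{\ell(x,r)}.\tag{10}$$
For the first inequality, we may assume that the left side is positive. Apply (3) and (4) to $\log|f-f(x)|$ truncated to $[\log L(x,r),\log\ell(x,r')]$.

For the second, truncate $\log|f^{-1}-x|$ to $[\log r,\log r']$ and extend it to $Y$ by $\log r'$. Apply (3), (4) and (5) on the ring $\ell(x,r)\le|y-f(x)|\le L(x,r')$.

For $x,a,b\in B(x_0,R/5)$, estimate (9) holds at both radii $|a-x|$ and $|b-x|$. Put $t=|a-x|/|b-x|$. Then (9) and (10) bound the ratio in the theorem by $\Lambda^2t^Q$ if $t\ge1$, and by $\Lambda^2t^{1/Q}$ if $t\le1$. ∎

## 4. Proof of Theorem A

Let $n\ge3$ and $T>0$. Let $f:\Omega\to Y$ be a $Q$-immersion with $\overline B(0,e^T)\subset\Omega$.

A *lift* of a map $\phi$ is a continuous map $g$ with $f\circ g=\phi$. A *branch* is a lift of the identity on an open set. Two lifts on a connected set coincide if they agree at one point.

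### Lifting triangles

Put $u(x)=\min(\log^+|x|,T)$. Choose countably many branches $g_i:V_i\to\Omega$ whose images cover $\Omega$. Using Borel representatives, define
$$\rho=\sup_i1_{V_i}|d(u\circ g_i)|.$$
Partition $\Omega$ into Borel sets $A_j\subset g_j(V_j)$. If $g_i(y)\in A_j$, then $g_i=g_j$ near $y$. Hence $\rho^n\le\sum_j1_{f(A_j)}|d(u\circ g_j)|^n$ a.e., and (2) gives
$$\|\rho\|_n\le Q^\theta\|du\|_n\le2Q^\theta T^{1/n}.\tag{11}$$

Fix a closed equilateral triangle $\Delta\subset\mathbb R^2$ of area $1$. For an affine map $\phi:\Delta\to Y$, put
$$e(\phi)=\operatorname{Lip}(\phi)\,\|\rho\circ\phi\|_{L^n(\Delta)}.$$
Call $\phi$ *regular* if each $u\circ g_i\circ\phi$ belongs to $W^{1,n}_{\rm loc}(\operatorname{int}\Delta\cap\phi^{-1}V_i)$, with gradient bounded a.e. by $\operatorname{Lip}(\phi)\,\rho\circ\phi$.

A random affine map is almost surely regular if the points $\phi(q)$, $q\in\Delta$, have uniformly bounded densities. To see this, take $W$ in a countable exhaustion of $V_i$ by relatively compact open sets. Approximate $u\circ g_i$ on $W$ by smooth functions, uniformly and in $W^{1,n}$, with summable errors. By Fubini's theorem, the compositions with $\phi$ converge almost surely in $W^{1,n}(\operatorname{int}\Delta\cap\phi^{-1}W)$, and the chain rule passes to the limit.

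**Lemma 4 (continuation).** There is an absolute constant $C_1$ with the following property. Let $\phi$ be regular, let $p$ be a vertex of $\Delta$, and let $f(x)=\phi(p)$. If
$$T':=u(x)+C_1e(\phi)<T,$$
then $\phi$ has a lift $g$ on $\Delta$ with $g(p)=x$ and $u\circ g\le T'$.

*Proof.* Let $\Delta_t=p+t(\Delta-p)$ for $0\le t\le1$. Suppose $g$ is a lift on $\Delta_t$ with $g(p)=x$. Locally $g$ equals some $g_i\circ\phi$. Morrey's inequality in the plane, with exponent $3\le n$, gives
$$\operatorname*{osc}_{\Delta_t}(u\circ g)\le C_1t^{1/3}\|\nabla(u\circ g)\|_{L^3(\Delta_t)}\le C_1e(\phi).$$
So every such partial lift lies in the compact set $S=\overline B(0,e^{T'})$.

By compactness, there is $\delta>0$ such that each $z\in S$ has a branch $h_z$ on $B(f(z),\delta)$ with $h_z(f(z))=z$. For $z'$ near $z$, the branches $h_z$ and $h_{z'}$ agree at $f(z')$, and hence on their common domain.

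Let $\pi$ be the nearest-point projection onto $\Delta_t$. The formula
$$q\mapsto h_{g(\pi q)}(\phi(q))$$
extends $g$ to a lift on $\Delta_{\min(1,t+\varepsilon)}$, where $\varepsilon>0$ does not depend on $t$. Starting at $t=0$, we reach $t=1$ in finitely many steps. ∎

### Closing loops

**Proposition 5.** There is an absolute constant $C_2$ with the following property. Let $m\ge1$ be an integer, and let $\gamma:[0,1]\to B_X(0,1)$ be a path. Assume:

1. $f\circ\gamma$ is a closed loop in $B_Y(0,1)$.
2. For each $t$, there is a branch on $B(f(\gamma(t)),4\cdot2^{-m})$ through $\gamma(t)$, with values in $B_X(0,1)$.
3. $T\ge C_2Qm^{3/2}$.

Then $\gamma(0)=\gamma(1)$.

*Proof. Step 1: choosing triangles.* For $0\le k\le m$, let $\mathcal N_k$ be a maximal $2^{-k}$-separated subset of $B_Y(0,1)$, with $\mathcal N_0=\{0\}$. For each *label* $(k,z)$, with *center* $z\in\mathcal N_k$, choose a point $\xi_{k,z}$ uniformly in $B(z,2^{-k})$. Make these choices independently.

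A *triangle of level $k\ge1$* is an ordered triple of labels from levels $k-1$ and $k$ whose centers are pairwise within $5\cdot2^{-k}$. Repetitions are allowed. It determines a random affine map $\phi$ sending the vertices of $\Delta$ to the chosen points.

We have $\operatorname{Lip}(\phi)\le C2^{-k}$ and $\phi(\Delta)\subset B(z,7\cdot2^{-k})$, where $z$ is the first center. Every $q\in\Delta$ has a barycentric coordinate of at least $1/3$. Conditioning on the points with other labels shows that $\phi(q)$ has density at most $(3\cdot2^k)^n$. So $\phi$ is almost surely regular, and
$$\mathbb E\,e(\phi)^n\le C^n\int_{B(z,7\cdot2^{-k})}\rho^n.$$

If a point $y$ belongs to this ball, all three centers lie within $12\cdot2^{-k}$ of $y$. By volume comparison, this happens for at most $(2\cdot25^n)^3$ triangles of level $k$.

Let $e_k$ be the largest value of $e(\phi)$ at level $k$. Summing over triangles gives $\mathbb E e_k^n\le C^n\|\rho\|_n^n$, so $\mathbb Ee_k\le C\|\rho\|_n$. By (11), we can fix the points so that every triangle is regular and
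$$C_1\sum_{k=1}^me_k\le CmQ^\theta T^{1/n}<T.\tag{12}$$
The last inequality holds for large $C_2$, because $1/\theta\le3/2$.

*Step 2: replacing the loop by polygons.* Choose $0=t_0<\dots<t_N=1$ so that each $f(\gamma[t_j,t_{j+1}])$ has diameter less than $2^{-m}$. Put $y_j=f(\gamma(t_j))$.

Choose $z_{k,j}\in\mathcal N_k$ with $|z_{k,j}-y_j|<2^{-k}$ and $z_{k,N}=z_{k,0}$. Put $p_{k,j}=\xi_{k,z_{k,j}}$, and let $P_k$ be the closed polygon through $p_{k,0},\dots,p_{k,N}$.

We prove by downward induction that $P_k$ has a lifted path $\widetilde P_k$ such that:

- $u\le C_1\sum_{i>k}e_i$ on $\widetilde P_k$;
- $\widetilde P_k$ is closed if and only if $\gamma$ is closed.

For $k=m$, let $b_j$ be the branch in assumption 2 at $t_j$. Its domain contains $[p_{m,j},p_{m,j+1}]$ and $f(\gamma[t_j,t_{j+1}])$. Uniqueness of lifts gives $b_j(y_{j+1})=\gamma(t_{j+1})$. So $b_j=b_{j+1}$ on their common domain.

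Lifting the $j$th edge by $b_j$ therefore gives a path on which $u=0$. It is closed exactly when $b_0=b_N$, that is, when $\gamma(0)=\gamma(1)$.

*Step 3: the induction.* Join $P_k$ to $P_{k-1}$ by the strip of triangles
$$(p_{k,j},\,p_{k,j+1},\,p_{k-1,j}),\qquad(p_{k,j+1},\,p_{k-1,j},\,p_{k-1,j+1}),\qquad0\le j<N.$$
All have level $k$, and each has a vertex on $P_k$. By (12) and Lemma 4, each lifts through the value of $\widetilde P_k$ at that vertex, with $u\le C_1\sum_{i\ge k}e_i$.

By uniqueness, these lifts agree with $\widetilde P_k$ along the edges of $P_k$. Consecutive triangles share an edge with an endpoint on $P_k$, so their lifts agree on that edge too. Thus the whole strip lifts, and this defines $\widetilde P_{k-1}$.

Both ends of the strip map to the segment $[p_{k,0},p_{k-1,0}]$. Their lifts agree everywhere or nowhere. So $\widetilde P_{k-1}$ is closed exactly when $\widetilde P_k$ is.

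Finally, $P_0$ is constant, so its lift is closed. ∎

### Completion of the proof

Let $\Lambda$ be as in (9). Set
$$m=\lceil\log_2(36(2\Lambda)^9)\rceil,\qquad T=C_2Qm^{3/2},\qquad r=e^{-T}/20.$$
Then $m\le CQ\log(2Q)$, so $r\ge e^{-CQ^3}$.

Let $f$ be a $Q$-immersion of $B(0,1)$. Suppose $f(a)=f(b)$ for distinct $a,b\in B(0,r)$, and put $d=|a-b|$.

If $B(a,2d)$ contains distinct points at distance at most $d/2$ with the same image, replace $a,b$ by that pair and repeat. All pairs stay in $B(0,9r)$. The process stops, because a local homeomorphism is uniformly locally injective on compact sets. For the final pair, $f$ is injective on $B(x,d/4)$ for every $x\in[a,b]$.

Rescale the domain by $x\mapsto(x-a)/(2d)$. Now $a=0$ and $|b|=1/2$, and $f$ is injective on $B(x,1/8)$ for all $x\in[0,b]$. Since $9r<1/2$ and $d<2r$, the new domain contains $B(0,1/(8r))\supset\overline B(0,e^T)$.

For $x\in[0,b]$ write $L_x=L(x,1/16)$ and $\ell_x=\ell(x,1/16)$. By (9), $L_x\le\Lambda\ell_x$.

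Suppose $x,x'\in[0,b]$ and $0<|x-x'|\le1/16$. Take $z$ at distance $1/16$ from $x$ on the ray through $x'$. Both $x$ and $z$ lie in $\overline B(x',1/16)$, so
$$L_x\le\Lambda|f(z)-f(x)|\le2\Lambda L_{x'}.$$
Hence $L_x\le(2\Lambda)^8L_{x'}$ for all $x,x'\in[0,b]$.

Normalize the target so that $f(0)=0$ and $\sup_xL_x=1/9$. Then $f([0,b])\subset B(0,1)$, and
$$\ell_x\ge(2\Lambda)^{-9}/9\ge4\cdot2^{-m}.$$
By (5), the segment $[0,b]$ satisfies the assumptions of Proposition 5. So $b=0$, a contradiction. ∎

## 5. Proof of Theorem C

We use two classical results.

- *Pólya–Szegő inequality.* Symmetric decreasing rearrangement does not increase $\|du\|_n$.
- *Lévy's inequality* (see [L]). A $\lambda$-Lipschitz function $F$ on $S^{n-1}$ satisfies $\sigma\{F>\int F\,d\sigma+s\}\le2e^{-cns^2/\lambda^2}$.

First let $f$ be defined on $\mathbb R^n$. It is proper by Theorem B, and hence onto. We may assume $x=f(x)=0$.

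The case $Q=1$ follows from (1), so write $Q=1+T^{-2}$. We must show
$$\log\big(L(0,r)/\ell(0,r)\big)\le CT^{-1/4}.$$
By Theorem B, we may assume that $T$ exceeds a large absolute constant. If $n\le T$, then $K=Q^{n-1}\le e^{1/T}$, and (1) suffices. So assume $n>T$.

Define
$$\mu(r)=\int\log|f(r\omega)|\,d\sigma,\qquad M(r)=\Big(\int|f(r\omega)|^nd\sigma\Big)^{1/n},\qquad V(z,r)=|f(B(z,r))|^{1/n}.$$
Write $V(r)=V(0,r)$, and put
$$\delta=\sup_{r>0}\big(\log L(0,r)-\mu(r)\big).$$
Theorem B gives $0\le\delta\le C$. We claim that $\delta\le CT^{-1/4}$, and may assume $\delta>0$.

*Step 1: volume is bounded by a spherical mean.* Let $\phi\ge0$ be Lipschitz with compact support, and let $\psi=\phi\circ f^{-1}$. Integration by parts gives $n\int\psi\le\int|y||d\psi|$. Changing variables,
$$n\int\phi J\le Q\int|f||d\phi|J^\theta.$$
Let $\phi$ tend to $1_{B(0,R)}$ through linear radial cutoffs. For a.e. $R$, Hölder's inequality yields
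$$V(R)^n\le QR^{n-1}M(R)\Big(\int J(R\omega)\,d\sigma\Big)^\theta.$$
The last integral equals $R^{-n}V(R)^n\beta(R)$, where $\beta(R)=RV'(R)/V(R)$. Thus $V(R)\le QM(R)\beta(R)^\theta$.

By (5) and Theorem B, $\log(V(e^{2T})/V(e^T))\le QT+C$. So we can choose such an $R\in[e^T,e^{2T}]$ with $\beta(R)\le Q+C/T$. For this $R$,
$$\log V(R)\le\log M(R)+C/T.\tag{13}$$

*Step 2: the maximum is bounded by volume.* For $0<s<s'$, consider the function
$$\min\{\log^+(s'/|f^{-1}-z|),\ \log(s'/s)\}.$$
Its symmetric decreasing rearrangement falls from $\log(s'/s)$ to $0$ between the radii $V(z,s)$ and $V(z,s')$. By Pólya–Szegő, (3) and (4),
$$V(z,s)\le(s/s')^{1/Q}V(z,s').$$

Let $\varepsilon=e^{-T}$, and let $f_\varepsilon(z)$ be the average of $f$ over $B(z,\varepsilon)$. For $|z|\le1$,
$$\|Df_\varepsilon(z)\|\le\frac{QV(z,\varepsilon)}\varepsilon\le\frac Q\varepsilon\Big(\frac\varepsilon{R-1}\Big)^{1/Q}V(R).$$
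By Theorem B, $|f_\varepsilon-f|\le C\sqrt\varepsilon\,L(0,1)$ at $0$ and on the unit sphere. Integrate $Df_\varepsilon$ along a radius. Since $(1-1/Q)\log(R/\varepsilon)\le3/T$, we obtain
$$\log L(0,1)\le\log V(R)-\log R+C/T.\tag{14}$$

*Step 3: concentration.* By Theorem B, the function $w(\omega)=\log|f(R\omega)|$ satisfies $|w(\omega)-w(\omega')|\le C|\omega-\omega'|^{1/2}$. Put
$$F(\omega)=\inf_{\omega'}\big(w(\omega')+\lambda|\omega-\omega'|\big),\qquad\lambda=C^2/\delta.$$
Then $F$ is $\lambda$-Lipschitz and $0\le w-F\le\delta/4$. Lévy's inequality gives
$$\sigma\{w>\mu(R)+\delta/2\}\le2e^{-cn\delta^4}.$$
Since $w\le\mu(R)+\delta$ everywhere,
$$M(R)^n\le e^{n\mu(R)}\big(e^{n\delta/2}+2e^{n(\delta-c\delta^4)}\big).$$
As $\delta\le C$, we may decrease $c$ so that $c\delta^4\le\delta/2$. Therefore
$$\log M(R)\le\mu(R)+\delta-c\delta^4+C/n.\tag{15}$$

*Step 4: growth of the mean.* On $1\le|z|\le R$, the values of $\log|f|$ lie in an interval of length $Q\log R+C$. By (3) and (4),
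$$\mu(R)-\mu(1)\le(Q\log R)^\theta(Q\log R+C)^{1/n}\le Q\log R+C/n\le\log R+C/T.\tag{16}$$

Adding (13)–(16) gives
$$\log L(0,1)-\mu(1)\le\delta-c\delta^4+C/T.$$
Each map $z\mapsto f(rz)$ has the same $\delta$. Applying the inequality to these maps and taking the supremum over $r$ gives $c\delta^4\le C/T$. This proves the claim.

Let $\iota(z)=z/|z|^2$. The map $\iota\circ f\circ\iota$ extends to a $Q$-embedding of $\mathbb R^n$ fixing $0$, because points are removable [V1, §17]. For this map, the claim reads
$$\mu(r)-\log\ell(0,r)\le CT^{-1/4}\quad\text{for all }r.$$
Adding the two bounds proves the global statement.

Now let $f$ be defined on any domain. Choose $r_j\to0$ realizing $H(x,f)$, and put
$$f_j(z)=\frac{f(x+r_jz)-f(x)}{L(x,r_j)}.$$
By Theorem B and the Arzelà–Ascoli theorem, a subsequence converges locally uniformly to an embedding of $\mathbb R^n$. A homeomorphic limit of $K$-quasiconformal maps is $K$-quasiconformal [V1, §37]. For the limit map, $L(0,1)/\ell(0,1)=H(x,f)$, so the global statement applies. ∎

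## 6. Sharpness and a Hilbert space corollary

The Euclidean map $x\mapsto|x|^{H-1}x$ has linear dilatation at most $H$. At a unit vector $e_1$ it satisfies $L(e_1,1)/\ell(e_1,1)\ge2^H-1$. So the bound $\log\eta_Q(1)\le CQ\log(2Q)$ is optimal up to the logarithmic factor. This map and its inverse also show that the exponents $Q$ and $1/Q$ in Theorem B are sharp.

For Theorem A, let $W$ multiply the polar angle in the first two coordinates by $6$. For $H\ge6$, the map
$$x\mapsto W\big(e_1+|x|^{6/H-1}x\big)$$
is an $H$-immersion of the unit ball. The map $W$ identifies two points at distance $1/2$ from $e_1$, with polar angles $\pm\pi/6$. So the optimal dimension-free injectivity radius lies between $e^{-CH^3}$ and $2^{-H/6}$.

**Corollary.** Let $\mathcal H$ be an infinite-dimensional Hilbert space. Let $P_j$ be increasing finite-rank orthogonal projections converging strongly to the identity, with ranges $E_j$. Let $f:\mathcal H\to\mathcal H$ be a $C^1$ local diffeomorphism.

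Suppose there is $H$ with the following property: for every $R$ and all sufficiently large $j$, the operators $P_jDf(x)|_{E_j}$, for $x\in E_j$ with $|x|<R$, are invertible with condition number at most $H$. Then $f$ is an $\eta_H$-quasisymmetric homeomorphism onto $\mathcal H$.

*Proof.* Fix distinct $x,a,b\in\bigcup_jE_j$. Apply Theorems A and B to $P_jf|_{E_j}$ on a sufficiently large ball, and let $j\to\infty$. This gives
$$|f(a)-f(x)|\le\eta_H\Big(\frac{|a-x|}{|b-x|}\Big)|f(b)-f(x)|.$$
By continuity, the inequality holds throughout $\mathcal H$. Since $f$ is nonconstant, it is injective and quasisymmetric. A quasisymmetric image of a complete space is complete [TV]. So $f(\mathcal H)$ is both closed and open, and equals $\mathcal H$. ∎
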